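\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{outcome}{Outcome}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
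\newcommand{\fQ}{\mathfrak Q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\oM}{\overline{\mathfrak M}}
\newcommand{\oN}{\overline{\mathfrak N}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\sT}{\mathsf T}
\newcommand{\Lot}{\otimes^{\mathbb L}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\argmin}{argmin}
\DeclareMathOperator{\argmax}{argmax}

\title{Logarithmic Moduli of Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every moduli space of sheaves or complexes on a projective simple normal crossing degeneration has a logarithmic resolution. This is a moduli space of perfect complexes on expansions which maps properly to the given space and agrees with it on the smooth fibres. There is no hypothesis on the rank, the dimension of the support, the stability condition or the dual complex. As a consequence, Gieseker stable sheaves of any dimension and Bridgeland stable complexes on simple normal crossing Calabi--Yau threefolds have a logarithmic Donaldson--Thomas theory, which computes the invariants of a smoothing.

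The construction uses parabolic sheaves whose weights lie in the logarithmic structure of the base. The weights are selected by geometric invariant theory for a torus. Perfectness follows from a tiling of Euclidean space by the resulting weight polyhedra.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $X\to S$ be a projective simple normal crossing degeneration. Semistable sheaves on its fibres have proper moduli spaces \cite{Sim}, and so do Bridgeland semistable complexes \cite{BLMNPS,LLLMPSZ}. These spaces cannot be used directly for counting. An object on the singular fibre $X_0$ need not be perfect, its self-extensions can be nonzero in infinitely many degrees, and the usual construction of a virtual class fails.

Gieseker's remedy is to let $X_0$ expand until the limit becomes perfect. It works for vector bundles on curves \cite{Gie,NS} and, under further hypotheses, for surfaces with smooth double locus \cite{GL,Kuh}. In higher dimension it has been carried out for quotients of a fixed sheaf and for stable pairs \cite{LW,MR,KH,KHR}. There the presentation singles out the limit. Without a presentation, a sheaf has many limits on many expansions, and the difficulty is to select one of them by an open condition. In a recent study of surface sheaves on the quintic \cite{She}, for example, properness is a hypothesis which is verified for particular Chern characters. In their paper on logarithmic coherent sheaves, Dell, Hu, Kennedy-Hunt, Manali Rahul and Schimpf \cite{DHKMS} identify higher rank logarithmic Donaldson--Thomas theory as a gap in the subject, and point to logarithmic moduli of complexes as a further goal. Both lead to one question.

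\begin{center}
\fbox{\parbox{0.92\linewidth}{\centering Can every moduli space of sheaves or complexes on $X/S$ be modified properly, over the singular fibres only, into a moduli space of perfect complexes on expansions?}}
\end{center}

We prove that it can. We do not look for a substitute for Gieseker or Bridgeland stability on expansions. Instead we keep whichever stability condition is given on $X_0$, and resolve its moduli space.

\begin{outcome}\label{out1}
For each finite type open substack $\fM$ of the stack of complexes on $X/S$, we construct an open substack $\fN$ of the stack of perfect complexes on a family of expansions, such that derived pushforward is a proper morphism $\fN\to\fM$.
\end{outcome}

\begin{outcome}\label{out2}
We obtain deformation invariant virtual counts of stable objects on simple normal crossing Calabi--Yau threefolds, for Gieseker and Bridgeland stability alike.
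\end{outcome}

Theorem \ref{thmA} makes Outcome \ref{out1} precise. Theorem \ref{thmB} and Corollary \ref{corC} concern Outcome \ref{out2}.

\subsection{The logarithmic resolution}
Write $\cA=[\mathbb A^1/\mathbb G_m]$ and $I=\{1,\dots,r\}$. Let $S$ be a scheme of finite type over $\mathbb C$, with a function $t$. A \emph{semistable family} is a flat projective morphism $X\to S$ of pure relative dimension $d$, together with line bundles with sections $(L_i,x_i)_{i\in I}$ and an isomorphism $\bigotimes L_i\cong\cO_X$ taking $\prod x_i$ to $t$. We require the induced map $X\to S\times_\cA\cA^I$ to be smooth. Semistable degenerations over a curve are examples. So are $d$-semistable simple normal crossing varieties, smoothable or not, with $S$ a point and $t=0$.

For an Artin fan $\cB$ over $\cA$ we put $\cB_S=\cB\times_\cA S$ and $X_\cB=X\times_S\cB_S$. A \emph{family of expansions} is a logarithmic modification $\pi\colon\cX\to X_\cB$ such that $\cX\to\cB_S$ is flat with reduced fibres.

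\begin{maintheorem}\label{thmA}
Let $X/S$ be a semistable family and let $\fM$ be a finite type open substack of the stack of complexes on $X/S$. There exist
\begin{itemize}
\item a smooth quasi-compact Artin fan $\cB\to\cA$, which is an isomorphism over the open point,
\item a projective family of expansions $\pi\colon\cX\to X_\cB$ with $\omega_{\cX/\cB_S}\cong\pi^*\omega_{X/S}$, and
\item an open substack $\fN$ of the stack of perfect complexes on $\cX/\cB_S$,
\end{itemize}
with the following properties.
\begin{enumerate}
\item The rule $G\mapsto R\pi_*G$ defines a proper morphism $\mu\colon\fN\to\fM$ of Deligne--Mumford type. It is an isomorphism over $\{t\neq0\}$.
\item Let $G$ be a geometric point of $\fN$, let $F=R\pi_*G$, and let $L$ be a line bundle on the corresponding fibre of $X$. Then $\Ext^i(G,G\otimes\pi^*L)\to\Ext^i(F,F\otimes L)$ is injective for all $i\le0$.
\end{enumerate}
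\end{maintheorem}

For torsion free sheaves on a nodal curve, a proper morphism of this kind out of Gieseker's space was found by Nagaraj and Seshadri \cite{NS}. Theorem \ref{thmA} extends their picture to all dimensions and all moduli problems of complexes. Strictly semistable objects are allowed.

\subsection{Virtual classes}
Since $\fN$ is open in a stack of perfect complexes, it carries their usual deformation theory. Part (2) of Theorem \ref{thmA} controls the amplitude.

\begin{maintheorem}\label{thmB}
Suppose that the objects of $\fM$ are simple, so that $\fM$ is a $\mathbb G_m$-gerbe over an algebraic space $\oM$, and that $\oM$ is proper over $S$. Let $d\le3$, and assume one of the following.
\begin{enumerate}
\item[(a)] $\Ext^i(F,F\otimes\omega_{X/S})=0$ for all $i\le d-3$ and all geometric points $F$ of $\fM$.
\item[(b)] $d=3$ and $\omega_{X/S}$ is pulled back from $S$.
\end{enumerate}
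Then the rigidification $\oN$ of $\fN$ by scalars is a proper Deligne--Mumford stack over $S$. It has a perfect obstruction theory over $\cB_S$, with tangent space $\Ext^1(G,G)$ and obstruction space $\Ext^2(G,G)$. The resulting classes $[\oN_s]^\vir$, for closed points $s\in S$, have the following properties.
\begin{enumerate}
\item If $t(s)\ne0$, then $[\oN_s]^\vir$ is the usual virtual class of $\oM_s$.
\item For any operational Chow class $\gamma$ on $\oM$, the degree of $\mu^*\gamma\cap[\oN_s]^\vir$ is locally constant in $s$.
\item If $t(s)=0$, then $[\oN_s]^\vir=\sum_\tau\ell_\tau\,[\oN_{s,\tau}]^\vir$. Here $\tau$ runs over the boundary divisors of $\cB$, the integer $\ell_\tau$ is the order of $t$ along $\tau$, and $\oN_{s,\tau}$ is the preimage of $\tau$.
\end{enumerate}
\end{maintheorem}

Hypothesis (a) is automatic for sheaves when $d\le2$. The hypothesis on $\fM$ holds for Gieseker semistable pure sheaves with a fixed Hilbert polynomial, when no fibre carries strictly semistable ones \cite{Sim}. This is the case whenever the values of the polynomial have no common factor. It also holds for the semistable objects of a fixed class for a stability condition over $S$, again in the absence of strictly semistable objects \cite[Theorem 21.24]{BLMNPS}. Such stability conditions exist on projective families \cite{LLLMPSZ}.

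\begin{maincorollary}\label{corC}
Let $X\to S$ be a projective semistable degeneration of threefolds over a connected smooth curve, with $\omega_{X/S}$ trivial and singular fibre $X_0$. Let $\fM$ be a stack of Gieseker semistable pure sheaves of any dimension, or of Bridgeland semistable objects, of a fixed class and with no strictly semistable points. Then the Donaldson--Thomas invariant of every smooth fibre equals
\[
\deg\,[\oN_0]^\vir=\sum_\tau\ell_\tau\deg\,[\oN_{0,\tau}]^\vir ,
\]
a virtual count of perfect complexes on expansions of $X_0$.
\end{maincorollary}

Three limitations should be noted. First, the points of $\fN$ are a priori complexes even when $\fM$ parametrizes sheaves. Second, $\fN$ depends on choices. When $X_0$ is the special fibre of a degeneration over which $\fM$ is defined, $\mu_*[\oN_0]^\vir$ is the specialization of the generic virtual class, so it does not depend on them. We do not prove independence in other cases. Third, stability is a global condition on $X_0$, and we do not express the terms in Corollary \ref{corC} as products of invariants of the components.

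\subsection{Parabolic sheaves with moving weights}
Let us describe the construction when $\fM$ parametrizes sheaves. Near a point where $x_1\cdots x_r=t$, a vector $a=(a_i)$ with entries in the logarithmic structure of the base defines a divisorial module $\cC_a$. For a finite set of such weights $b$, we replace a sheaf $F$ by compatible flat quotients of the sheaves $F\otimes\cC_b$. These \emph{linked quotients} are modules over an algebra $\Lambda$, and they are parametrized by ordinary Quot schemes on $X$. Boundedness is therefore automatic.

Each weight is pinned down by asking its quotient to be stable for a torus action, and we use one weight for each chamber of linearizations. Properness then comes from geometric invariant theory. The main point is that these stability conditions, taken together, force perfectness.

\begin{maintheorem}[Theorem \ref{thm:perfect}]\label{thmD}
Every stable linked quotient is a perfect $\Lambda$-module.
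\end{maintheorem}

A partial tilting bundle then carries perfect $\Lambda$-modules to perfect complexes on expansions. So parabolic sheaves do detect expansions, once their weights are allowed to move with the base.

\subsection{Origin of the ideas}
The modules $\cC_a$ are the conic modules of toric geometry \cite{BG,FMS}. With constant rational weights, modules over $\Lambda$ are parabolic sheaves in the sense of \cite{BV}. Linked quotients are a sheaf version of linked Grassmannians \cite{Oss} and of the local models in \cite{Fal}.

Matroid subdivisions describe degenerating torus orbits in the work of Kapranov and Lafforgue \cite{Kap,Laf}. Families of subspaces like those of Proposition \ref{prop:tiling} occur as flocks in \cite{BDP}. Tilings by polymatroids are extracted from degenerating linear series in \cite{AE}, and from exact linked nets in \cite{dLE}. We go in the other direction, and deduce exactness from stability by way of a tiling.

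Torus stability was used to select expansions for Hilbert schemes of points in \cite{GHH}. The criterion by which we recognize perfect modules is a form of the normality condition of Li and Wu \cite{LW}.

\subsection*{Conventions}
We work over $\mathbb C$. Test schemes are locally Noetherian, and we assume $r\geq2$, which can be arranged by adding the pair $(\cO_X,1)$. The \emph{stack of complexes} is Lieblich's algebraic stack of relatively perfect complexes with no negative self-extensions on fibres \cite{Lie}. The \emph{stack of perfect complexes} is its open substack of objects that are perfect on the total space. An \emph{alteration} of a cone complex is a subdivision followed by passage to finite index sublattices. It induces a proper morphism of Artin fans of Deligne--Mumford type. We fix a relatively very ample line bundle $\cO(1)$ on $X$, and often suppress pullbacks from the notation.

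\section{Weights and expansions}

In this section a finite set of weights gives rise to a sheaf of algebras and to a family of expansions. We compare their derived categories.

\subsection{Alcoves}
For $J\subset I$, let $e_J\in\RR^I$ be the indicator vector and $J^c$ the complement. Put $W=\RR^I/\RR e_I$, with lattice $W_\ZZ$. When a representative of $a\in W$ is needed, we take the one with $a_r=0$. The subsets $\argmin(a)$ and $\argmax(a)$ of $I$ do not depend on this choice.

An \emph{alcove} is the closure of a component of the complement of the hyperplanes $a_i-a_j\in\ZZ$. Alcoves are unimodular simplices. Those contained in the cube $[0,1]^{r-1}$ are called \emph{standard}. Each standard alcove has $0$ as a vertex, and every alcove is a lattice translate of a standard one.

A \emph{polytrope} is a polytope in $W$ cut out by inequalities $a_i-a_j\le c_{ij}$. Its preimage in $\RR^I$ is closed under coordinatewise maximum and minimum. It is \emph{integral} if the $c_{ij}$ can be taken to be integers, and it is then a union of faces of alcoves. Its \emph{blocks} are the classes of the equivalence relation ``$a_i-a_j$ is constant''. Its direction space is spanned by the vectors $e_B$ with $B$ a block.

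The \emph{braid cones} are the cones of the arrangement $u_i=u_j$ in $W$. Each is spanned by the vectors $e_J$ that it contains.

\subsection{Conic modules}
Let $\Sigma$ be a finite cone complex with an integral function $\ell$, linear on cones and positive away from the origin. Let $\cB\to\cA$ be the associated morphism of Artin fans. An integral conewise linear function $\gamma$ gives a line bundle $\cO(\gamma)$ on $\cB$, locally generated by the monomial $s^{-\gamma}$.

The stack $\cB\times_\cA\cA^I$ is the Artin fan of
\[
\widetilde\Sigma=\Bigl\{(v,y)\in\Sigma\times\RR^I_{\ge0}\ :\ \textstyle\sum y_i=\ell(v)\Bigr\}.
\]
Over a cone $\sigma$ of $\Sigma$ its monomials are the $s^\gamma x^m$ with $m\in\ZZ^I$, subject to the relation $s^\ell=x_1\cdots x_r$.

\begin{definition}
A \emph{weight} is an integral conewise linear map $a\colon\Sigma\to W$ such that, on each cone, $a/\ell$ takes values in a single alcove. The \emph{conic module} $\cC_a$ is spanned over $\sigma$ by the monomials $s^\gamma x^m$ with
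\[
\gamma+\ell m_i+a_i\ge0\quad\text{on $\sigma$, for all $i\in I$.}
\]
We also write $\cC_a$ for its pullback to $X_\cB$.
\end{definition}

Thus $\cC_0=\cO$, and multiplication sends $\cC_a\otimes\cC_{a'}$ to $\cC_{a+a'}$. For an alcove $\Delta$, let $n_{ji}$ be the value of $\lfloor a_j-a_i\rfloor$ on its interior, and put $N_i=\bigotimes_jL_j^{\otimes n_{ji}}$.

\begin{lemma}\label{lem:conic}
The sheaf $\cC_a$ is flat over $\cB_S$, and its formation commutes with pullback along maps of cone complexes. If $a/\ell$ takes values in $\Delta$, there is a surjection
\[
\textstyle\bigoplus_{i\in I}N_i\otimes\cO(a_i)\longrightarrow\cC_a .
\]
\end{lemma}

\begin{proof}
We work over a cone on which $a/\ell\in\Delta$. For fixed $m$, the minimum of the functions $\ell m_i+a_i$ is attained at an index $i(m)$ which depends only on $\Delta$ and $m$. So the minimum is linear. On toric charts $\cC_a$ is therefore free over the base, with basis
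\begin{equation}\label{eq:basis}
s^{-\min_i(\ell m_i+a_i)}\,x^m,\qquad m\in\ZZ^I/\ZZ e_I .
\end{equation}
This proves the first sentence. Normalize $m$ so that $m_i=0$ for $i=i(m)$. Then $m_j\ge-n_{ji}$ for all $j$. So \eqref{eq:basis} is a multiple of $s^{-a_i}\prod_jx_j^{-n_{ji}}$, which lies in $\cC_a$ and generates $N_i\otimes\cO(a_i)$.
\end{proof}

A \emph{marking} is a finite family $\fm$ of weights, containing $0$, whose differences are also weights. Its members are called \emph{marks}. It defines a coherent sheaf of algebras
\[
\Lambda=\textstyle\bigoplus_{b,b'\in\fm}\cC_{b'-b}
\]
on $X_\cB$, flat over $\cB_S$. A $\Lambda$-module is a family of $\cO$-modules $(G_b)_{b\in\fm}$ with unital associative multiplication maps $\cC_{b'-b}\otimes G_b\to G_{b'}$. The modules $\Lambda_b=(\cC_{b'-b})_{b'}$ are locally projective. For a complex $F$ on $X_\cB$ and a complex $\mathbf G$ of $\Lambda$-modules we have
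\begin{equation}\label{eq:adj}
\Hom_\Lambda(F\Lot\Lambda_0,\mathbf G)=\Hom(F,G_0).
\end{equation}

A complex of $\Lambda$-modules is \emph{perfect} if it is locally quasi-isomorphic to a bounded complex of finitely generated projective modules. Suppose that a bounded coherent complex has finite Tor dimension over the base and is perfect on one fibre. Then it is perfect near that fibre. Indeed, a high syzygy is flat over the base and projective on the fibre, so it is projective nearby.

\subsection{From weights to expansions}

\begin{construction}\label{con:psi}
Let $a$ be a weight. We define a function $\psi_a$ on $\widetilde\Sigma$ by induction over the faces $\{y_i=0\text{ for }i\notin I'\}$, where $I'\subset I$. If $I'=\{i\}$, put $\psi_a=a_i$. Otherwise let $i<j$ be the two smallest elements of $I'$. A point $(v,y)$ lies on a segment parallel to $e_j-e_i$ whose ends are in the faces $y_j=0$ and $y_i=0$. Let $\alpha$ and $\beta$ be the values of $\psi_a$ at these ends, and put
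\[
\psi_a(v,y)=\max_{k\in\ZZ}\ \min(\alpha+ky_j,\ \beta-ky_i).
\]
On the segment, this is a convex function with end values $\alpha$ and $\beta$, whose slopes lie in a set of two consecutive integers.

The piecewise linear function $\alpha-\beta$ vanishes where $y_i+y_j=0$, so it is bounded by a multiple of $y_i+y_j$. Hence only finitely many $k$ matter, and $\psi_a$ is piecewise linear with integral slopes. The definitions on different faces agree, because $i,j$ remain the two smallest elements of any subset of $I'$ which contains both. Note that $\psi_0=0$.
\end{construction}

Given a marking, choose a projective subdivision $\Sigma'$ of $\widetilde\Sigma$ on which every $\psi_b$ is linear. By weak semistable reduction \cite{AK,Mol}, we may replace $\Sigma$ by an alteration and $\Sigma'$ by its pullback so that $\Sigma$ is smooth and the toric morphism given by $\Sigma'\to\Sigma$ is flat with reduced fibres. We always assume that this has been done. We obtain a family of expansions $\pi\colon\cX\to X_\cB$, with line bundles $\cL_b=\cO(\psi_b)$.

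\begin{proposition}\label{prop:tilting}
The morphism $\cX\to\cB_S$ is Gorenstein, with dualizing sheaf $\pi^*\omega_{X/S}$. For all marks $b,b'$ we have
\[
R\pi_*(\cL_{b'}\otimes\cL_b^{-1})=\cC_{b'-b},
\]
compatibly with multiplication and with any base change $T\to\cB_S$.
\end{proposition}

\begin{proof}
The toric morphisms given by $\Sigma'\to\Sigma$ and $\widetilde\Sigma\to\Sigma$ are flat and Cohen--Macaulay. In each case the toric boundary of the source is the scheme-theoretic preimage of the toric boundary of the target. So both have trivial relative dualizing sheaf. The first claim follows because $X$ is smooth over $S\times_\cA\cA^I$.

Everything in the second claim is flat over $\cB$, so it suffices to prove it for the toric varieties over a cone $\sigma$ of $\Sigma$. Fix a monomial $s^\gamma x^m$ and put
\[
f=\psi_{b'}-\psi_b+\gamma+\langle m,y\rangle .
\]
The corresponding graded piece of $H^i$ is the reduced cohomology $\widetilde H^{i-1}(\{f<0\})$; see \cite[Section 9.1]{CLS}. We show that $\{f<0\}$ is empty if the monomial lies in $\cC_{b'-b}$, and contractible otherwise.

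On any segment used in Construction \ref{con:psi}, each of $\psi_b$ and $\psi_{b'}$ has a slope which increases at most once, and by one. So the slopes of $f$ lie in a set of two consecutive integers, and $f$ is monotone on the segment.

For $1\le k\le r$, consider tuples $(v,w,y_{k+1},\dots,y_r)$ with $v\in\sigma$, whose remaining entries are nonnegative with sum $\ell(v)$. Put
\[
f_k(v,w,y_{k+1},\dots,y_r)=\min_{j\le k}f\Bigl(v,\ we_j+\sum_{i>k}y_ie_i\Bigr),
\]
so that $f_1=f$. Adding $w$ to $y_{k+1}$ projects the domain of $f_k$ onto that of $f_{k+1}$, and the fibres are segments. On such a segment the $k$ functions in the minimum are monotone, and they agree at the end $w=0$. Hence $f_k$ is monotone there. Its minimum over the segment is attained at an end, and equals $f_{k+1}$.

It follows that $\{f_k<0\}\to\{f_{k+1}<0\}$ is surjective with convex fibres. It has local sections, given by the ends of the segments. Gluing these by a partition of unity shows that it is a homotopy equivalence. Finally,
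\[
f_r=\min_i(\gamma+\ell m_i+b'_i-b_i)
\]
is linear on $\sigma$, because $b'-b$ is a weight. So $\{f_r<0\}$ is convex, and it is empty exactly when $s^\gamma x^m\in\cC_{b'-b}$.
\end{proof}

For $T\to\cB_S$ and a complex $G$ on $\cX_T$, put
\[
\Psi G=\bigl(R\pi_*(G\otimes\cL_b)\bigr)_{b\in\fm}.
\]
This is a complex of $\Lambda$-modules. The functor $\Psi$ has a left adjoint $\Phi$, the derived tensor product over $\Lambda$ with $\bigoplus\cL_b^{-1}$. Both functors commute with base change on $T$.

\begin{corollary}\label{cor:ff}
The functor $\Phi$ sends perfect complexes of $\Lambda$-modules to perfect complexes on $\cX_T$. On these complexes $\Psi\Phi\cong\mathrm{id}$, so $\Phi$ is fully faithful.
\end{corollary}

\begin{proof}
The assertions are local on $X_T$. We have $\Phi\Lambda_b=\cL_b^{-1}$, and $\Psi\cL_b^{-1}=\Lambda_b$ by Proposition \ref{prop:tilting}.
\end{proof}

\section{Flat truncations and their stability}

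We now fix $\fM$ and choose a marking adapted to it. The outcome is a proper moduli stack of $\Lambda$-modules.

\subsection{Flat truncations}
Let $F$ be the universal complex on $\fM$. Since $\fM$ is of finite type, we may fix an integer $n$ such that all fibres of $F$ lie in $D^{\ge-n}$. If $\fM$ parametrizes sheaves, one can take $n=0$.

A \emph{chart} is a smooth morphism $U\to\fM$ with $U$ affine and connected, together with a presentation
\[
F_U\cong[\,E\to P^{1-n}\to P^{2-n}\to\cdots\,].
\]
Here the complex is bounded, the $P^j$ are vector bundles, and $E$ is a $U$-flat coherent sheaf in degree $-n$. Such a presentation is obtained by truncating a resolution by vector bundles. We fix finitely many charts covering $\fM$. For sheaves we take $E=F_U$ and $P^j=0$.

\begin{definition}
Let $a$ be a weight with $a/\ell$ in a standard alcove, and let $T\to\cB\times_\cA\fM$ be a morphism. A \emph{flat truncation} of $F\Lot\cC_a$ is a morphism
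\[
F\Lot\cC_a\longrightarrow G_a
\]
on $X_T$ whose cone lies in $D^{<-n}$, where $G_a$ is a relatively perfect complex whose fibres lie in $D^{\ge-n}$ and have the same Hilbert polynomials as those of $F$.
\end{definition}

\begin{lemma}\label{lem:quot}
Flat truncations have no nontrivial automorphisms. Over a chart, they are exactly the complexes
\[
G_a=[\,E_a\to P^{1-n}\otimes\cC_a\to P^{2-n}\otimes\cC_a\to\cdots\,],
\]
where $E_a$ is a $T$-flat quotient of $E\otimes\cC_a$, with the same Hilbert polynomial as $E$, through which the map to $P^{1-n}\otimes\cC_a$ factors.

Likewise, morphisms $F\Lot\Lambda_0\to\mathbf G$ whose components are flat truncations correspond to quotient $\Lambda$-modules $(E_b)$ of $E\otimes\Lambda_0$ whose components are of this form.
\end{lemma}

\begin{proof}
A flat truncation factors uniquely through
\[
\tau_{\ge-n}(F\Lot\cC_a)=[\,E\otimes\cC_a\to P^{1-n}\otimes\cC_a\to\cdots\,].
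\]
The resulting map is bijective on cohomology sheaves in degrees greater than $-n$, and surjective in degree $-n$. Let $K$ be its kernel in degree $-n$. Then $G_a$ is the cone of $K[n]\to\tau_{\ge-n}(F\Lot\cC_a)$. The identification is unique, because $\Hom(K[n+1],G_a)=0$. This cone is the complex in the statement, with $E_a=(E\otimes\cC_a)/K$.

The terms $P^j\otimes\cC_a$ are flat over $T$. So the fibres of $G_a$ lie in $D^{\ge-n}$ if and only if $E_a$ is flat. Moreover $P^j\otimes\cC_a$ has the same Hilbert polynomial as $P^j$. Indeed, by Lemma \ref{lem:conic} it lies in a connected flat family which contains the member with $a=0$. So the two conditions on Hilbert polynomials agree. The same argument applies to $\Lambda$-modules.
\end{proof}

\subsection{Stability for a single weight}\label{sec:git}
Fix a standard alcove $\Delta$. The cone over $\Delta$ is smooth, with coordinates $d_1,\dots,d_r$ whose sum is $\ell$. Let $\cA_\Delta$ be its Artin fan and $a$ the tautological weight. Write $\fQ_\Delta\to\cA_\Delta\times_\cA\fM$ for the stack of flat truncations of $F\Lot\cC_a$.

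Over a chart we have
\[
\cA_\Delta\times_\cA U=[U_\Delta/\TT],\qquad U_\Delta=\Spec\cO(U)[\delta_1,\dots,\delta_r]/(\delta_1\cdots\delta_r-t).
\]
Here $\TT$ is the torus with character lattice $\bigoplus_{i<r}\ZZ a_i$, and $\delta_k$ is the canonical section of $\cO(d_k)$. The ring of invariants of $U_\Delta$ is $\cO(U)$. Put
\[
A=\textstyle\bigoplus_{i\in I}A_i,\qquad A_i=E\otimes N_i .
\]
Write $A_J$ for the sum over $J\subset I$, and $\pr_J$ for the projection onto $A_J$. Let $\Quot(A)$ parametrize subsheaves $K\subset A$ whose quotient has the Hilbert polynomial of $E$. By Lemmas \ref{lem:conic} and \ref{lem:quot},
\[
\fQ_\Delta\times_\fM U=[Y/\TT]
\]
for a closed invariant subscheme $Y\subset U_\Delta\times_U\Quot(A)$. The torus acts on $\Quot(A)$ by scaling the summands.

Fix an integer $\nu$ which is large enough for all charts and all standard alcoves. Then $K\mapsto H^0(K(\nu))$ embeds $\Quot(A)$ equivariantly in the Grassmannian of subspaces of codimension $h=\chi(E(\nu))$ in
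\[
V=\textstyle\bigoplus V_i,\qquad V_i=H^0(A_i(\nu)).
\]
For a geometric point $K$, let $\rho_K(J)$ be the dimension of the image of $V_J$ in $V/H^0(K(\nu))$. Put $H=\{p\in\RR^I:\sum p_i=h\}$ and $p(J)=\sum_{i\in J}p_i$. We identify $H$ with $\RR^{r-1}$ by dropping the last coordinate.

The convex hull of the multidegrees of the nonzero Pl\"ucker coordinates of $K$ is the polymatroid base polytope
\[
\wt(K)=\{p\in H: p(J)\le\rho_K(J)\text{ for all }J\}.
\]
The maximum of $p(J)$ on $\wt(K)$ is $\rho_K(J)$, and the support function of $\wt(K)$ is linear on each braid cone \cite{Edm,GGMS}.

Let $\sT\subset W$ be a cone cut out by inequalities of the form $u_i\le u_j$. Let $\sT^\circ$ be the cone of linear forms which are nonpositive on $\sT$. The support function of $\wt(K)+\sT^\circ$ equals that of $\wt(K)$ on $\sT$, and is infinite elsewhere. Hence
\begin{equation}\label{eq:Z}
Z(K,\sT):=\wt(K)+\sT^\circ=\{p\in H: p(J)\le\rho_K(J)\text{ whenever }e_J\in\sT\}.
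\end{equation}
The normal cones of this polyhedron are unions of braid cones.

Consider the line bundle $\mathcal H=(\det R\Gamma(G_a(\nu)))^{(-1)^n}$ on $\fQ_\Delta$. Over a chart it is the Pl\"ucker bundle, tensored with a line bundle from $[U_\Delta/\TT]$. By the graded Nakayama lemma, we may refine our charts so that the latter bundle is $\cO(\langle q,a\rangle)$ for some $q=q(U,\Delta)\in\ZZ^{r-1}$.

Call $p\in\mathbb Q^{r-1}$ \emph{generic} if $p(J)\notin\ZZ$ for all nonempty $J\subset I\setminus\{r\}$.

\begin{definition}
Let $p$ be generic. A point of $\fQ_\Delta$ is \emph{$p$-stable} if, over some chart, a section of a positive power of $\mathcal H\otimes\cO(-\langle p,a\rangle)$ does not vanish there.
\end{definition}

By flat base change this does not depend on the chart. It defines an open substack $\fQ^p_\Delta\subset\fQ_\Delta$.

\begin{lemma}\label{lem:git}
A geometric point $(\delta,K)$ of $Y$ is $p$-stable if and only if $p-q\in Z(K,\sT)$, where $\sT\subset W$ is the cone on which the linear part of $d_k$ is nonnegative for all $k$ with $\delta_k\ne0$. The morphism $\fQ^p_\Delta\to\fM$ is proper and of Deligne--Mumford type, and it is an isomorphism over $\{t\ne0\}$.
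\end{lemma}

\begin{proof}
A Pl\"ucker coordinate of multidegree $p'$ is a section of the Pl\"ucker bundle twisted by $\cO(-\langle p',a\rangle)$. Sections of high powers of our linearization are spanned over $\cO(U)$ by monomials in the Pl\"ucker coordinates and the $\delta_k$. A monomial of the right weight which is nonzero at $(\delta,K)$ exists exactly when $p-q\in\wt(K)+\sT^\circ$.

By \eqref{eq:Z} and genericity, $p-q$ then lies in the interior of this polyhedron. So the weights of the nonzero coordinates span, and the stabilizer is finite. Thus every semistable point is stable in the sense of geometric invariant theory. The quotient stack is therefore proper over the GIT quotient, which is projective over $\Spec\cO(U_\Delta)^\TT=U$.

Over $\{t\ne0\}$ we have $\cC_a=\cO$. The only flat truncation is $F$ itself, and it is stable because $\sT=0$.
\end{proof}

\begin{example}
Let $r=2$ and $n=0$, and let $F$ be the skyscraper sheaf at a point of the double locus. For $0<a_1<\ell$ the sheaf $F\otimes\cC_a$ has length two, and its flat truncations form a $\mathbb P^1$. For $0<p<1$ the stable ones form the open $\TT$-orbit. There are no stable ones with $a_1\in\{0,\ell\}$. So stability forces the weight into the interior of the interval, which by Construction \ref{con:psi} inserts a bubble.
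\end{example}

\subsection{Stable linked quotients}\label{sec:marking}
For each chart, consider the finite arrangement of hyperplanes $p(J)=k$ in $H$, where $\emptyset\ne J\subsetneq I$ and $k\in\{0,\dots,h\}$. Choose a finite set $\Pi$ of generic vectors such that $\Pi-q(U,\Delta)$ meets every chamber of this arrangement, for all $U$ and $\Delta$.

Let $\alpha=(\Delta_\alpha,p_\alpha)$ run over the pairs consisting of a standard alcove and an element of $\Pi$. Consider the cone
\[
C=\{(\ell,(b^\alpha)_\alpha):\ \ell\ge0,\ b^\alpha\in\ell\Delta_\alpha\}.
\]
Its Artin fan is the fibre product of the $\cA_{\Delta_\alpha}$ over $\cA$. We take the following functions on $C$ as marks.
\begin{itemize}
\item The function $0$.
\item The \emph{primary marks} $b^\alpha$.
\item The \emph{auxiliary marks} $\max(b+\theta e_I,b')$. Here $b,b'$ are primary marks with the same alcove, $i,j\in I$, and $\theta=\frac12(u_i+u_j)$ for $u=b'-b$. The maximum is taken coordinatewise.
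\end{itemize}
An auxiliary mark lies in the same dilated alcove as $b$ and $b'$. Let $\Sigma$ be an alteration of $C$ on which these functions form a marking, and which is fine enough for Proposition \ref{prop:tilting}. This fixes $\cB$, $\Lambda$ and $\cX$ for the rest of the paper.

\begin{definition}
Let $U$ be a chart and let $T\to\cB\times_\cA U$ be a morphism. A \emph{linked quotient} is a quotient $\Lambda$-module $(E_b)$ of $E\otimes\Lambda_0$ whose components define flat truncations as in Lemma \ref{lem:quot}. It is \emph{stable} if the component at each primary mark $b^\alpha$ is $p_\alpha$-stable.
\end{definition}

\begin{proposition}\label{prop:proper}
The stack of stable linked quotients is a proper Deligne--Mumford stack over $U$. It is isomorphic to $U$ over $\{t\ne0\}$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:git}, the fibre product over $U$ of the stacks $\fQ^{p_\alpha}_{\Delta_\alpha}\times_\fM U$ is proper and Deligne--Mumford. It maps to the Artin fan of $C$, and its base change to $\cB$ is again proper and Deligne--Mumford. The flat truncations at the remaining marks form a projective scheme over this base change.

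It remains to impose that the kernels of the maps $E\otimes\cC_b\to E_b$ form a $\Lambda$-submodule. This is the vanishing of finitely many morphisms to the flat sheaves $E_{b'}$, which is a closed condition. Over $\{t\ne0\}$ we have $\cB_S=S$ and every $E_b$ equals $E$.
\end{proof}

\section{Stable linked quotients are perfect}

We first show that a stable linked quotient extends from the marks to all weights. We then read off a finite projective resolution from the extension.

\subsection{Tilings}
In this subsection we work over an algebraically closed field, with $A$, $V$ and $H$ as in Section \ref{sec:git}. For $u\in W$ and $K\in\Quot(A)$, put
\[
\ini_uK=\bigoplus_{\theta\in\RR}\pr_{\{u=\theta\}}\bigl(K\cap A_{\{u\ge\theta\}}\bigr).
\]
This is the limit of $K$ under a one-parameter subgroup of $\TT$, so it is again a point of $\Quot(A)$. Its Pl\"ucker vector is the part of the Pl\"ucker vector of $K$ which lies on the face of $\wt(K)$ where $u$ is maximal. In particular it depends only on that face. For example,
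\begin{equation}\label{eq:in}
\ini_{e_J}K=\pr_{J^c}K\oplus(K\cap A_J).
\end{equation}

Let $\ell$ be a positive integer and let $\Delta$ be an alcove. For $b\in\ell\Delta$, write $\sT_b$ for the tangent cone of $\ell\Delta$ at $b$. It is cut out by inequalities $u_i\le u_j$. An \emph{upper level set} of $u\in W$ is a nonempty proper subset of $I$ of the form $\{u>\theta\}$. If $u\in\sT_b$, then $e_J\in\sT_b$ for every upper level set $J$ of $u$.

\begin{proposition}\label{prop:tiling}
Let $\mathsf V$ be a finite set of lattice points of $\ell\Delta$, with a point $K_b\in\Quot(A)$ for each $b\in\mathsf V$. Put $\rho_b=\rho_{K_b}$ and $Z_b=Z(K_b,\sT_b)$. Assume the following for all $b,b'\in\mathsf V$.
\begin{enumerate}
\item[(i)] $\pr_{\argmin(b'-b)}K_b\subset K_{b'}$.
\item[(ii)] $\rho_b(J)+\rho_{b'}(J^c)\le h$ for every upper level set $J$ of $b'-b$.
\item[(iii)] The $Z_b$ have nonempty interior and cover $H$.
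\end{enumerate}
Then there is a subdivision of $\ell\Delta$ into integral polytropes, with vertex set $\mathsf V$, and an extension of $b\mapsto K_b$ to a map $\ell\Delta\to\Quot(A)$, $a\mapsto K_a$, with the following properties.
\begin{enumerate}
\item If $a$ lies in the relative interior of a cell, then $K_a=\bigoplus_B(K_a\cap A_B)$, where $B$ runs over the blocks of that cell.
\item For every $a$,
\[
\bigcap_{b\in\mathsf V}\pr_{\argmin(b-a)}^{-1}(K_b)\ \subset\ K_a\ \subset\ \sum_{b\in\mathsf V}\pr_{\argmin(a-b)}K_b .
\]
\item If $a$ and $a+e_J$ lie in a common cell, then $\pr_{J^c}K_a=K_{a+e_J}\cap A_{J^c}$.
\end{enumerate}
\end{proposition}

\begin{proof}
\noindent\textbf{Step 1: a convex function.}
Let $p\in Z_b$ and $p'\in Z_{b'}$, and let $J$ be an upper level set of $b'-b$. Then $e_J\in\sT_b$ and $e_{J^c}\in\sT_{b'}$. So \eqref{eq:Z} and (ii) give
\[
p(J)\le\rho_b(J)\le h-\rho_{b'}(J^c)\le p'(J).
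\]
The vector $b'-b$ is a nonnegative combination of such $e_J$. Hence
\begin{equation}\label{eq:monotone}
\langle p'-p,\ b'-b\rangle\ge0 .
\end{equation}
In particular the linear function $b'-b$ is constant on $Z_b\cap Z_{b'}$. So the $Z_b$ have disjoint interiors, and by (iii) they tile $H$.

Each $Z_b$ is a union of closed chambers of the arrangement $p(J)=k$. Assign the gradient $b$ to the chambers in $Z_b$. The gradients of two adjacent chambers have the same restriction to the common wall. So affine functions with these gradients can be matched across each wall. There is no monodromy around a face of codimension two, since all the functions agree on that face. As $H$ is simply connected, we obtain a continuous function $\varphi$ on $H$ with gradient $b$ on $Z_b$. It is convex by \eqref{eq:monotone}, and its domains of linearity are the $Z_b$.

\medskip\noindent\textbf{Step 2: the dual subdivision.}
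The Legendre transform of $\varphi$ induces a subdivision of the convex hull of $\mathsf V$, with vertex set $\mathsf V$, which is dual to the tiling. The tangent cones at $b$ of the cells containing $b$ are the normal cones of $Z_b$. Their union is $\sT_b$. So the convex hull of $\mathsf V$ has the same tangent cone as $\ell\Delta$ at each of its vertices, and it therefore equals $\ell\Delta$.

The normal cones of $Z_b$ are convex unions of braid cones, so they are cut out by inequalities $u_i\le u_j$. Thus the cells are integral polytropes, and every edge is parallel to some $e_J$.

\medskip\noindent\textbf{Step 3: the extension.}
Let $[b,b']$ be an edge, with $b'-b$ a positive multiple of $e_J$. On the dual facet, $p(J)$ is maximal on $Z_b$ and minimal on $Z_{b'}$. Hence $\rho_b(J)+\rho_{b'}(J^c)=h$. Write $K^0=H^0(K(\nu))$. The subspace
\[
\pr_{J^c}K^0_b\oplus\pr_JK^0_{b'}\subset V
\]
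has codimension $(h-\rho_b(J))+(h-\rho_{b'}(J^c))=h$. By (i) and \eqref{eq:in}, it is contained in both $\ini_{e_J}K_b^0$ and $\ini_{-e_J}K^0_{b'}$, which also have codimension $h$. Therefore
\[
\ini_{e_J}K_b=\ini_{-e_J}K_{b'}=:K_{bb'} .
\]

Now let $a$ lie in the relative interior of a cell $c$, and let $b$ be a vertex of $c$. We define
\[
K_a=\ini_{a-b}K_b .
\]
The vector $a-b$ lies in the relative interior of a normal cone of $Z_b$. For $u\in\sT_b$, the face of $\wt(K_b)$ where $u$ is maximal is the intersection of $\wt(K_b)$ with the corresponding face of $Z_b$. So $K_a$ is constant on the relative interior of $c$.

For the same reason, $K_a=\ini_{a-b}K_{bb'}$ for every edge $[b,b']$ of $c$. The sheaf $K_{bb'}$ is split along $J$ and $J^c$, so $e_J$ is constant on its polytope. Hence $\ini_{a-b}K_{bb'}=\ini_{a-b'}K_{bb'}$. The edge graph of $c$ is connected, so $K_a$ does not depend on $b$.

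\medskip\noindent\textbf{Step 4: the three properties.}
The sheaf $\ini_{a-b}K_b$ is split along the level sets of $a-b$. For general $a\in c$ these are the blocks of $c$. This proves (1).

For (2), fix a block $B$ and an index $i\in B$. Represent the points of $c$ by vectors whose $i$-th coordinate is zero. There is then a coordinatewise smallest point $b^-$ and a coordinatewise largest point $b^+$, and both are vertices of $c$. The sets
\[
J^-=\argmin(a-b^-),\qquad J^+=\argmax(a-b^+)=\argmin(b^+-a)
\]
are unions of blocks and contain $i$, so they contain $B$. The definition of $\ini$ gives
\[
K_a\cap A_{J^-}=\pr_{J^-}K_{b^-},\qquad K_a\cap A_{J^+}=K_{b^+}\cap A_{J^+}.
\]
The first equality shows that $K_a\cap A_B$ lies in the sum in (2). If $z$ is a local section of the intersection in (2), the second equality shows that $\pr_{J^+}z\in K_a$. Then $\pr_Bz\in K_a$ by (1). Summing over $B$ proves both inclusions.

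For (3), let $b$ be a vertex of the smallest cell containing $a$. For small $\epsilon>0$,
\[
K_{a+\epsilon e_J}=\ini_{a-b+\epsilon e_J}K_b=\ini_{e_J}K_a .
\]
The open segment from $a$ to $a+e_J$ lies in the relative interior of a single cell. Arguing in the same way from its other end gives $\ini_{e_J}K_a=\ini_{-e_J}K_{a+e_J}$. Now compare the components in $A_{J^c}$.
\end{proof}

\subsection{The resolution}

\begin{theorem}\label{thm:perfect}
Every stable linked quotient is a perfect $\Lambda$-module.
\end{theorem}

\begin{proof}
A linked quotient is flat over the base, so we may work over an algebraically closed field. Write $X$ for the fibre. If $t\ne0$, then $X$ is smooth and $\Lambda$ is a matrix algebra, so there is nothing to prove.

Otherwise the given point of $\cB$ lies in the stratum of a nonzero cone $\sigma$. Choose a lattice point in the relative interior of $\sigma$. It defines a morphism $\cA\to\cB$, and our point lifts to the closed point of $\cA$. By Lemma \ref{lem:conic} we may pull everything back along this morphism. So we may assume that $\ell$ is a positive integer, that the marks are points of $W_\ZZ$, and that we are on the fibre $s=0$ of a base with $t=s^\ell$. Marks with the same value have the same quotient, since $1\in\cC_0$ links them in both directions.

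\medskip\noindent\textbf{Step 1: the ring of all weights.}
Every $a\in W_\ZZ$ is now a weight. Put $\cR=\bigoplus_{a\in W_\ZZ}\cC_a$. Let $\xi_i\in\cC_{e_i}$ be the monomial $1$ for $i<r$, and the monomial $s$ for $i=r$. After trivializing the $L_i$ locally, the basis \eqref{eq:basis} gives
\begin{equation}\label{eq:R}
\cR=\cO_X[\xi_i,w_i^{\pm1}]\big/\bigl(\xi_i^\ell-w_ix_i,\ \textstyle\prod w_i-1,\ \prod\xi_i\bigr),
\end{equation}
where $w_i$ has degree $\ell e_i$. Write $\xi_J=\prod_{i\in J}\xi_i$.

Let $a,a'$ be lattice points in $\ell\Delta$, for a standard alcove $\Delta$. Put $u=a'-a$, represented so that $\min u=0$. Multiplication by $\prod\xi_i^{u_i}$ maps $\cC_a$ to $\cC_{a'}$. It sends the $i$-th generator in Lemma \ref{lem:conic} to $s^{u_i}$ times the $i$-th generator. Since $s=0$, the square
\begin{equation}\label{eq:square}
\begin{array}{ccc}
A&\xrightarrow{\ \pr_{\argmin(a'-a)}\ }&A\\
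\downarrow&&\downarrow\\
E\otimes\cC_a&\xrightarrow{\quad\prod\xi_i^{u_i}\quad}&E\otimes\cC_{a'}
\end{array}
\end{equation}
commutes.

\medskip\noindent\textbf{Step 2: extending the linked quotient.}
Fix a standard alcove $\Delta$. For a mark $b$ lying in $\ell\Delta$, let $K_b$ be the kernel of $A\to E_b$. We apply Proposition \ref{prop:tiling} to the set $\mathsf V$ of values of the primary marks with alcove $\Delta$.

Hypothesis (i) follows from \eqref{eq:square}.

For (iii), Lemma \ref{lem:git} shows that $p_\alpha-q\in Z_{b^\alpha}$. By \eqref{eq:Z}, the polyhedron $Z_{b^\alpha}$ then contains the whole chamber of $p_\alpha-q$. Every chamber occurs, by the choice of $\Pi$.

For (ii), let $J$ be an upper level set of $u=b'-b$. There is an auxiliary mark $b''=\max(b+\theta e_I,b')$ with $\theta$ strictly between the values of $u$ on $J^c$ and those on $J$. Then $\argmin(b''-b)=J^c$ and $\argmin(b''-b')=J$. By \eqref{eq:square}, the sheaf $K_{b''}$ contains $\pr_{J^c}K_b\oplus\pr_JK_{b'}$. Taking sections in degree $\nu$ and comparing codimensions gives
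\[
h\le(h-\rho_b(J))+(h-\rho_{b'}(J^c)),
\]
which is (ii). So we obtain a subdivision of $\ell\Delta$ and sheaves $K_a$.

Let $\mathcal K\subset E\otimes\cR$ be the graded submodule generated by the kernels of the maps $E\otimes\cC_b\to E_b$, over all marks $b$. Put
\[
\widetilde E=(E\otimes\cR)/\mathcal K .
\]
These kernels form a $\Lambda$-submodule, so $\widetilde E_b=E_b$ for every mark $b$.

Let $a\in\ell\Delta$ be a lattice point. By \eqref{eq:square}, the preimage of $\mathcal K_a$ in $A$ contains the sum in Proposition \ref{prop:tiling}(2), and is contained in the intersection there. It therefore equals $K_a$, and
\begin{equation}\label{eq:ext}
\widetilde E_a=A/K_a\qquad\text{for all }a\in\ell\Delta\cap W_\ZZ .
\end{equation}
Locally on $X$, the units $w_i$ make $\widetilde E$ periodic under $\ell W_\ZZ$. So \eqref{eq:ext}, for the various standard alcoves, describes it in every degree.

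\medskip\noindent\textbf{Step 3: exactness.}
We claim that for all $a\in W_\ZZ$ and $\emptyset\ne J\subsetneq I$, the sequence
\begin{equation}\label{eq:exact}
\widetilde E_{a+e_J}\xrightarrow{\ \xi_{J^c}\ }\widetilde E_a\xrightarrow{\ \xi_J\ }\widetilde E_{a+e_J}
\end{equation}
is exact. The segment from $a$ to $a+e_J$ is an edge of an alcove. By periodicity we may assume that it lies in $\ell\Delta$, with $\Delta$ standard. It then lies in a cell, because the cells are integral polytropes.

By \eqref{eq:square}, the two maps in \eqref{eq:exact} are induced by $\pr_J$ and $\pr_{J^c}$. A local section $z$ of $A$ represents an element of the kernel of $\xi_J$ exactly when
\[
\pr_{J^c}z\in K_{a+e_J}\cap A_{J^c}=\pr_{J^c}K_a .
\]
The equality is Proposition \ref{prop:tiling}(3). The condition means that $z\in K_a+A_J$, which describes the image of $\xi_{J^c}$.

\medskip\noindent\textbf{Step 4: a formula for Tor.}
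Localize at a closed point $x\in X$. Put $I_x=\{i:x_i(x)=0\}$ and fix $o\in I_x$. By \eqref{eq:R}, the ring $\cR/\xi_o$ is regular, and the $\xi_i$ with $i\in I_x\setminus\{o\}$ form a regular sequence in it. Put $\overline\cR=\cR/(\xi_i:i\in I_x)$. The degree zero part of $\overline\cR$ is the regular local ring of the stratum through $x$. Its nonzero degrees form the subgroup
\[
\Gamma=\ell W_\ZZ+\textstyle\sum_{j\notin I_x}\ZZ e_j ,
\]
and it has a unit in each of these degrees.

The $\cR$-module $\cR/\xi_o$ has the periodic resolution given by $\xi_o$ and $\xi_{I\setminus\{o\}}$. So \eqref{eq:exact} gives $\Tor^\cR_{>0}(\widetilde E,\cR/\xi_o)=0$. Hence $\widetilde E\Lot_\cR\overline\cR$ is the Koszul complex of $(\xi_i)_{i\in I_x\setminus\{o\}}$ on $\widetilde E/\xi_o\widetilde E$. In particular it is bounded.

Fix $a\in W_\ZZ$. For $J'\subset I_x$, let $U_{J'}\subset\widetilde E_a$ be the image of $\xi_{J'}$. Suppose that $o\notin J'$. By \eqref{eq:exact}, the kernel of $\xi_{J'}$ on $\widetilde E_{a-e_{J'}}$ lies in the image of $\xi_o$. So $\xi_{J'}$ induces an isomorphism
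\[
(\widetilde E/\xi_o\widetilde E)_{a-e_{J'}}\cong U_{J'}/U_{J'\cup\{o\}} .
\]
Thus the degree $a$ part of $\widetilde E\Lot_\cR\overline\cR$ is quasi-isomorphic to the total complex of the cube of inclusions $(U_{J'})_{J'\subset I_x}$.

\medskip\noindent\textbf{Step 5: vanishing away from the marks.}
We claim that this complex is acyclic unless $a$ is congruent to a mark modulo $\Gamma$. Suppose that $a$ is not congruent to a mark. We are free to translate $a$ by $\Gamma$, so we may assume that it lies in the relative interior of a cell $c\subset\ell\Delta$.

If some block $B$ of $c$ is disjoint from $I_x$, then $e_B\in\Gamma$. In that case we move $a$ along $e_B$ to the boundary of $c$. We arrive at a lattice point, because $c$ is an integral polytrope. After finitely many such moves, every block of $c$ meets $I_x$. Since $a$ is not a vertex, there are at least two blocks. Let $J$ be one of them. Both $J$ and $J^c$ meet $I_x$.

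For $m\in\ZZ^I$ put $I(m)=\argmin(\ell m+a)$. For small $\epsilon$ the points $a\pm\epsilon e_J$ lie in $\ell\Delta$. So $a_i-a_j\notin\ell\ZZ$ for $i\in J$ and $j\in J^c$, and each $I(m)$ is contained in $J$ or in $J^c$.

Modulo $s$, multiplication by $x_j$ sends the basis element \eqref{eq:basis} indexed by $m$ either to zero or to a basis element indexed by some $m'$ with $I(m')\subset I(m)$. Hence
\[
\cC_a=\cC_a^J\oplus\cC_a^{J^c},
\]
where the summands are spanned by the basis elements with $I(m)\subset J$ and $I(m)\subset J^c$. The sheaves $A_J$ and $A_{J^c}$ map onto $E\otimes\cC_a^J$ and $E\otimes\cC_a^{J^c}$. By Proposition \ref{prop:tiling}(1), the quotient $\widetilde E_a$ splits accordingly.

The image of $\xi_{J'}$ in $\cC_a$ is spanned by the basis elements with $I(m)\cap J'=\emptyset$. Therefore $U_{J'}$ is the direct sum of a piece which depends only on $J'\cap J$ and a piece which depends only on $J'\cap J^c$. So the cube is a sum of two cubes. The first is constant in the directions of $I_x\cap J^c$, and the second in the directions of $I_x\cap J$. Both total complexes are acyclic, and the claim follows.

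\medskip\noindent\textbf{Step 6: conclusion.}
The localized ring $\cR$ has a unique maximal homogeneous ideal $\mathfrak n$, generated by the maximal ideal of $x$ and the $\xi_i$ with $i\in I_x$. Tensor $\widetilde E\Lot_\cR\overline\cR$ over the regular local ring $\overline\cR_0$ with its residue field. By Steps 4 and 5, the groups $\Tor_k^\cR(\widetilde E,\cR/\mathfrak n)$ vanish for large $k$, and they live in degrees congruent to marks modulo $\Gamma$.

So the minimal graded free resolution of $\widetilde E$ is finite. After multiplying by homogeneous units, all its generators lie in the degrees of marks. Take the components of this resolution at the marks. The result is a finite resolution of $(E_b)$ at $x$ by finite sums of the modules $\Lambda_b$.
\end{proof}

\section{The logarithmic moduli space}

It remains to move the stable linked quotients to the expansions, and to construct the virtual class.

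\subsection{Construction and properness}

\begin{definition}\label{def:N}
Let $\fN$ be the substack of the stack of perfect complexes on $\cX/\cB_S$ whose objects $G$ satisfy the following conditions, where $\Psi G=(G_b)$.
\begin{enumerate}
\item $\Psi G$ is perfect over $\Lambda$, and the counit $\Phi\Psi G\to G$ is an isomorphism.
\item $F=G_0=R\pi_*G$ belongs to $\fM$.
\item Each multiplication map $F\Lot\cC_b\to G_b$ is a flat truncation.
\item At each primary mark $b^\alpha$, this flat truncation is $p_\alpha$-stable.
\end{enumerate}
\end{definition}

\begin{proof}[Proof of Theorem \ref{thmA}]
We first check that the conditions are open, each in the presence of the preceding ones. The complexes $G_b$ are relatively perfect, and their formation commutes with base change. Perfectness of $\Psi G$ on a fibre spreads to a neighbourhood. The cone of the counit is then perfect, so its vanishing on a fibre spreads too. Condition (2) is open because $\fM$ is open.

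In condition (3), a lower bound on the cohomological degrees of the fibres of a relatively perfect complex is an open condition. So is an upper bound on the degrees of the cone, by Nakayama's lemma. Hilbert polynomials are locally constant. Condition (4) is open by definition. So $\fN$ is an open substack, and $G\mapsto F$ defines a morphism $\mu\colon\fN\to\fM$.

Next let $\mathbf G$ be a perfect complex of $\Lambda$-modules over a geometric point, such that the components of $F\Lot\Lambda_0\to\mathbf G$ are flat truncations. Put $G=\Phi\mathbf G$, so that $R\pi_*G=F$. The cone of $F\Lot\Lambda_0\to\mathbf G$ lies in $D^{<-n}$, while $\mathbf G\otimes L[i]$ lies in $D^{\ge-n}$ for $i\le0$. By Corollary \ref{cor:ff} and \eqref{eq:adj}, the map
\begin{equation}\label{eq:inj}
\Ext^i(G,G\otimes\pi^*L)=\Ext^i_\Lambda(\mathbf G,\mathbf G\otimes L)\longrightarrow\Ext^i(F,F\otimes L)
\end{equation}
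is therefore injective for $i\le0$. This proves part (2) of the theorem.

Finally let $U$ be a chart. By Lemma \ref{lem:quot}, the functor $\Psi$ sends objects of $\fN\times_\fM U$ to stable linked quotients. Conversely, a stable linked quotient $(E_b)$ gives the complex
\[
\mathbf G=[\,(E_b)\to P^{1-n}\otimes\Lambda_0\to P^{2-n}\otimes\Lambda_0\to\cdots\,].
\]
It is perfect by Theorem \ref{thm:perfect}. So $\Phi\mathbf G$ is a perfect complex on the expansion. By \eqref{eq:inj} it has no negative self-extensions on fibres. It satisfies the conditions of Definition \ref{def:N} because $\Psi\Phi\mathbf G=\mathbf G$.

The two constructions are mutually inverse, by Corollary \ref{cor:ff} and condition (1). Thus $\fN\times_\fM U$ is the stack of stable linked quotients, and part (1) of the theorem follows from Proposition \ref{prop:proper}. The assertion about the dualizing sheaf is part of Proposition \ref{prop:tilting}.
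\end{proof}

\subsection{Virtual classes and degeneration}

\begin{proof}[Proof of Theorem \ref{thmB}]
The morphism $\mu$ is compatible with scalars. It therefore descends to a proper morphism $\oN\to\oM$ of Deligne--Mumford type, and $\oN$ is a proper Deligne--Mumford stack over $S$.

Let $G$ be a geometric point of $\fN$. By Theorem \ref{thmA}(2), it is simple and has no negative self-extensions. It is perfect and the expansion is Gorenstein, so Serre duality gives
\[
\Ext^j(G,G)^\vee\cong\Ext^{d-j}(G,G\otimes\pi^*\omega_{X/S}).
\]
In case (a), Theorem \ref{thmA}(2) shows that this vanishes for $j\ge3$. In case (b) it vanishes for $j>3$, and is one dimensional for $j=3$.

Write $f\colon\cX_\fN\to\fN$ for the universal expansion. The stack $\fN$ is open in the truncation of the derived stack of perfect complexes on $\cX/\cB_S$. The relative tangent complex of the latter is $Rf_*R\mathcal Hom(G,G)[1]$; see \cite{HLP,STV}. Dividing by the action of $B\mathbb G_m$ gives a derived enhancement of $\oN$. Its relative cotangent complex restricts to
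\[
\mathbb E=\Bigl(\operatorname{cone}\bigl(\cO\to Rf_*R\mathcal Hom(G,G)\bigr)[1]\Bigr)^\vee .
\]
So $\mathbb E$ is an obstruction theory for $\oN\to\cB_S$ in the sense of \cite{BF}.

In case (a), $\mathbb E$ is perfect of amplitude $[-1,0]$. In case (b), Serre duality and the identity of $G$ identify $h^{-2}(\mathbb E)$ with a line bundle, compatibly with base change. Hence $\tau_{\ge-1}\mathbb E$ is perfect of amplitude $[-1,0]$, and it is still an obstruction theory; compare \cite[Section 4.4]{HT}. In both cases the tangent and obstruction spaces are $\Ext^1(G,G)$ and $\Ext^2(G,G)$.

The morphism $\cB\to\cA$ is flat, so $\cB_S\to S$ is flat with fibres $\cB_s$ of pure dimension zero. Define $[\oN_s]^\vir$ to be the virtual pullback of $[\cB_s]$ in the sense of \cite{Man}. If $t(s)\ne0$, then $\cB_s$ is a point and $\pi$ is an isomorphism. This gives (1).

Virtual pullback commutes with Gysin pullback and with proper pushforward \cite{Man}. So for any smooth curve mapping to $S$, the classes $[\oN_s]^\vir$ are the Gysin restrictions of a single class on the family over that curve. Two points in a connected component of $S$ are joined by a chain of such curves, and $\oN$ is proper over $S$. This gives (2).

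If $t(s)=0$, then $[\cB_s]=\sum_\tau\ell_\tau[\cB_{s,\tau}]$, where $\cB_{s,\tau}$ is the preimage of the divisor $\tau$. Taking virtual pullbacks gives (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
Hypothesis (b) of Theorem \ref{thmB} holds. Serre duality gives $\Ext^2(G,G)\cong\Ext^1(G,G)^\vee$, so the virtual dimension is zero. Now apply parts (1)--(3) of that theorem with $\gamma=1$.
\end{proof}

\end{document}
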